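\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E\,}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\bd}{\mathbf d}
\newcommand{\bv}{\mathbf v}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Var}{\operatorname{Var}}
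\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{A Black Noise from a Nonlinear Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tsirelson asked whether a nonlinear hyperbolic equation can produce a black noise, and proposed a wave equation with a small parameter as a candidate. We prove that this equation has exactly one nonzero scale invariant random solution that is stationary in space and independent across a light cone. The noise of this solution is black. The solution is universal: it is the scaling limit of the Cauchy problem for every nonzero symmetric i.i.d.\ initial velocity with a finite fourth moment, however small. In particular, a one-dimensional array of random signs can have a black scaling limit.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

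Start the linear wave equation with a random velocity, independent from cell to cell, and look at the solution from far away. The central limit theorem gives a Gaussian field. Its amplitude is proportional to that of the data, and its initial velocity is a white noise.

A weak nonlinearity, acting equally on all scales, changes this picture. We show that the limit is then a single random solution, whatever the amplitude of the data. It still factorizes into independent parts, indexed by intervals of the initial line. But no nonzero centered additive random variable can be made out of these parts: the noise is black.

Black noises were discovered by Tsirelson and Vershik \cite{TV}. Their hierarchical construction gives existence, but does not single out one noise. Specific examples came later: the Brownian web \cite{Ts,EF}, sticky flows \cite{LR}, planar percolation \cite{SS}, the directed landscape \cite{HP,GGH}, and the critical stochastic heat flow \cite{GT}. These are scaling limits of arrays in two or more dimensions.

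In \cite[Sect.~8.2]{Ts} Tsirelson proposed another source, a deterministic wave equation. He wrote down the equation and the conditions on its random solution, and asked whether the solution exists, whether it is unique, and whether its noise is black. We answer all three questions affirmatively, for his equation and for a class of similar ones. It follows that a one-dimensional array of random signs can produce a black noise, which answers a question of \cite[Sect.~6.4]{Ts}. We know of no earlier work that settles either problem.

The persistence of randomness as the perturbation of the data vanishes is called spontaneous stochasticity. The idea goes back to Lorenz \cite{Lo}. Its universality is explained by a fixed point of a renormalization map in \cite{EB}, for a singular ordinary differential equation, and in \cite{MR}, for multi-scale lattice models. Our solution is such a fixed point for a partial differential equation.

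\emph{Existence.} The result is stated in Sect.~\ref{s:first}. Moment estimates (Sect.~\ref{s:size}) show that small solutions grow and large ones stay bounded, which gives nonzero limit points.

\emph{Uniqueness.} Solutions over adjacent intervals can be glued by a smooth map on a Banach space (Sect.~\ref{s:glue}). Two random solutions are then compared by Lindeberg's replacement argument (Sect.~\ref{s:uniq}), as in the contraction method with Zolotarev metrics \cite{NS}. The idea of a non-Gaussian fixed point near a Gaussian one is due to Wilson and Fisher \cite{WF}. The large block size and the separate treatment of one slow direction are borrowed from rigorous renormalization theory, see \cite{BS,BDH}.

\emph{Blackness.} If a nonzero additive random variable existed, the solution would be almost additive, more closely than the nonlinearity permits (Sect.~\ref{s:black}). Random signs are treated in Sect.~\ref{s:misc}.

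\section{A First Look at the Equation}\label{s:first}

\subsection{Random solutions}

Let $\eps>0$ be small and $H=(1+\eps)/2$. We consider the equation
\begin{equation}\label{wave}
u_{tt}-u_{xx}=\eps\, t^{H-2}\, g(t^{-H}u),\qquad x\in\R,\ t>0 .
\end{equation}
The function $g$ is odd and of class $C^4$, and $g,g',\dots,g^{(4)}$ are bounded. Denote by $B$ the standard Brownian motion and put
\[
h(v)=2\,\Ex g'(B(v))-1,\qquad\text{so that}\qquad h'(v)=\Ex g'''(B(v)) .
\]
Throughout we assume that
\begin{equation}\label{hyp}
h(0)>0,\qquad h \text{ has exactly one zero } v_*\in(0,\infty),\qquad h'(v_*)<0 .
\end{equation}

\begin{example}
The equation of \cite[Sect.~8.2]{Ts} is the case $g=\sin$. Here $h(v)=2e^{-v/2}-1$ and $v_*=2\ln2$. The functions $\tanh$ and $\arctan$ also satisfy \eqref{hyp}, since $g'(0)=1$ and $xg''(x)<0$ for $x\ne0$.
\end{example}

The following conditions are Tsirelson's.

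\begin{definition}
A continuous random field $u$ on $\R\times(0,\infty)$ is \emph{admissible} if it solves \eqref{wave} in the sense of distributions, is stationary in $x$, and its restrictions to $\{x<-t\}$ and $\{x>t\}$ are independent. It is \emph{scale invariant} if $\lambda^{-H}u(\lambda x,\lambda t)$ is distributed like $u$ for every $\lambda>0$.
\end{definition}

Given such a field, let $\F_{a,b}$ be the $\si$-field generated by its restriction to the triangle $\{a+t<x<b-t\}$.

\subsection{The result}

We recall the definitions of \cite[Sects.~3.4, 3.5, 6.1, 6.4]{Ts}. A \emph{noise} is a family of $\si$-fields $\F_{a,b}$, generating the whole $\si$-field, together with a continuous group of measure preserving shifts that acts on the family by translation. It is required that $\F_{a,c}$ and $\F_{c,b}$ be independent and generate $\F_{a,b}$, and that $\F_{a,b}$ be generated by all $\F_{a+\eta,b-\eta}$, $\eta>0$. The \emph{first chaos} consists of all $F\in L_2$ such that
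\[
F=\Ex(F\mid\F_{-\infty,c})+\Ex(F\mid\F_{c,\infty})\quad\text{for all } c .
\]
A nontrivial noise is \emph{black} if its first chaos is $\{0\}$.

\begin{theorem}\label{main}
There exist $\eps_0,c_0>0$, depending only on $g$, such that the following holds for $0<\eps\le\eps_0$.

(a) Apart from $u=0$, there is one and only one (in distribution) scale invariant admissible field $u^*$. It is distributed like $-u^*$, and $\Ex u^*(x,t)^2=v_\eps t^{1+\eps}$, where $v_\eps\to v_*$ as $\eps\to0$.

(b) The $\si$-fields $\F_{a,b}$ of $u^*$ form a black noise.

(c) Let $(\xi_k)_{k\in\Z}$ be i.i.d.\ and symmetric, with $0<\Ex\xi_0^4<\infty$, and let $\theta=\theta(\delta)\in[\delta^{c_0\eps},1]$. Let $u^\delta$ solve \eqref{wave} for $t\ge\delta$ with the data
\[
u^\delta(x,\delta)=0,\qquad u^\delta_t(x,\delta)=\theta\,\delta^{H-1}\xi_{\lfloor x/\delta\rfloor}.
\]
Then $u^\delta\to u^*$ in distribution as $\delta\to0$, in the topology of locally uniform convergence on $\R\times(0,\infty)$.
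\end{theorem}

For $\theta=1$ we have $u^\delta(x,t)=\delta^Hu^1(x/\delta,t/\delta)$, so that (c) describes the long time behavior of a single Cauchy problem. For $\theta(\delta)\to0$ the data vanish even in the scale invariant units, and the limit is still $u^*$.

Here is an informal explanation of \eqref{hyp}. Over a bounded range of scales the field is nearly Gaussian. Its normalized variance $w$ drifts slowly, $dw/d\ln t\approx\eps\,w\,h(w)$. Thus $0$ repels and $v_*$ attracts. The number $h'(v_*)$, responsible for the attraction, is also proportional to the third Hermite coefficient of $g$. Therefore a cubic term is created on every scale, and this is what makes the noise black.

\emph{Conventions.} Always $\eps\le1/50$, so $1/2\le H\le0.51$. The letter $N$ stands for a large power of $2$. Constants $C$ depend only on $g$; constants $C_N$ and the symbol $O_N$ may depend also on $N$. In every argument $N$ is chosen first and $\eps$ is then taken small. We put $\ga=2/5$, and $\|\cdot\|_p$ is the $L_p$ norm of a random variable.

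\subsection{Null coordinates}

For $\tau\ge0$ put $f_\tau(s,x)=(s+\tau)^{H-2}g((s+\tau)^{-H}x)$. Since $g$ is odd,
\begin{equation}\label{fb}
\begin{gathered}
|f_\tau|\le Cs^{H-2},\qquad |\partial_xf_\tau|\le C(s+\tau)^{-2},\\
|f_\tau(s,x)-g'(0)(s+\tau)^{-2}x|\le Cs^{-2-2H}|x|^3 .
\end{gathered}
\end{equation}
A \emph{$\tau$-solution} is a continuous function $X$ on $\{(a,b):a\le b\}$ such that for $a\le c\le b$,
\begin{equation}\label{add}
\begin{gathered}
X(a,b)=X(a,c)+X(c,b)+\eps J(a,c,b),\\
J(a,c,b)=\int_a^c\!\!\int_c^b f_\tau(\be-\al,X(\al,\be))\,d\be\,d\al .
\end{gathered}
\end{equation}
By \eqref{fb},
\begin{equation}\label{defect}
|J(a,c,b)|\le C\min(c-a,b-c)^H .
\end{equation}
We write $X(I)=X(a,b)$ for $I=[a,b]$. The \emph{restriction} of $X$ to $I$ is the collection of its values on subintervals of $I$. The function $X^{[\lambda]}(a,b)=\lambda^{-H}X(\lambda a,\lambda b)$ is a $(\tau/\lambda)$-solution.

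A \emph{flow} is a random $0$-solution that is stationary under translations, and whose restrictions to $(-\infty,0]$ and $[0,\infty)$ are independent. Its restrictions to non-overlapping intervals are then jointly independent. It is scale invariant if every $X^{[\lambda]}$ is distributed like $X$.

\begin{lemma}\label{null}
The formula $X(x-t,x+t)=2^Hu(x,t)$ identifies scale invariant admissible fields with scale invariant flows.
\end{lemma}

\begin{proof}
Equation \eqref{wave} becomes $-\partial_a\partial_bX=\eps f_0(b-a,X)$. For continuous $X$ this means that
\begin{equation}\label{rect}
X(a',b')=X(a,b')+X(a',b)-X(a,b)+\eps\int_a^{a'}\!\!\int_{b'}^bf_0(\be-\al,X(\al,\be))\,d\be\,d\al
\end{equation}
whenever $a\le a'<b'\le b$. By \eqref{fb} the right-hand side extends continuously to $a'=b'=c\in(a,b)$. Hence $X$ extends continuously to the diagonal. Scale invariance gives $X(c-t,c+t)\to0$ in probability as $t\to0$, so $X$ vanishes on the diagonal, and \eqref{rect} turns into \eqref{add}. Conversely, \eqref{rect} is the difference of two instances of \eqref{add}.
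\end{proof}

The Cauchy problem is treated similarly. By d'Alembert's formula,
\begin{equation}\label{resc}
u^\delta(x,t)=2^{-H}X^\delta(x-t+\delta,\,x+t-\delta),\qquad X^\delta=W^{[1/\delta]},
\end{equation}
where $W$ is the unique continuous solution of the Volterra equation
\begin{equation}\label{seed}
W(a,b)=2^{H-1}\theta\int_a^b\xi_{\lfloor x\rfloor}\,dx+\eps\iint_{a<\al<\be<b}f_2(\be-\al,W(\al,\be))\,d\al\,d\be .
\end{equation}
It is a $2$-solution. It is symmetric, that is, distributed like $-W$. For integers $j<k$, its restriction to $[j,k]$ is a function of $\xi_j,\dots,\xi_{k-1}$.

\section{The Size of a Solution}\label{s:size}

\subsection{Upper bounds}

\begin{lemma}\label{upper}
Let $X$ be a flow with $\sup_\ell\ell^{-H}\|X(0,\ell)\|_2<\infty$. Then for all $\ell>0$ and $p\ge2$,
\begin{equation}\label{bounded}
|\Ex X(0,\ell)|\le C_0\eps\ell^H,\qquad \|X(0,\ell)\|_p\le C_0\sqrt p\,\ell^H ,
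\end{equation}
where $C_0$ depends only on $g$. Every scale invariant flow satisfies the assumption.
\end{lemma}

\begin{proof}
We may take $\ell=1$. Bisecting $n$ times we get
\[
X(0,1)=S_n+T_n,\qquad S_n=\sum_{|I|=2^{-n}}X(I),\qquad T_n=\eps\sum_{k<n}\ \sum_{|I|=2^{-k}}J_I .
\]
Here $I$ runs over dyadic subintervals of $[0,1]$, and $J_I$ is the term $J$ for the bisection of $I$. For fixed $k$ the $J_I$ are independent and bounded by $C2^{-kH}$. By Hoeffding's inequality,
\begin{equation}\label{hoef}
\|T_n-\Ex T_n\|_p\le C\sqrt p\;\eps\sum_{k\ge0}2^{-k\eps/2}\le C\sqrt p .
\end{equation}
Also $\Var S_n=O(2^{-n\eps})\to0$. Hence $\|X(0,1)-\Ex X(0,1)\|_p\le C\sqrt p$. The mean $m(\ell)=\Ex X(0,\ell)$ satisfies $|m(2\ell)-2m(\ell)|\le C\eps\ell^H$ and $2^{-k}m(2^k)\to0$. Therefore
\begin{equation}\label{mean}
|m(1)|\le\sum_{k\ge0}2^{-k-1}|m(2^{k+1})-2m(2^k)|\le C\eps .
\end{equation}

Now let $X$ be any scale invariant flow; we need $X(0,1)\in L_2$. Denote an independent copy by a tilde. By \eqref{hoef}, $T_n-\tilde T_n$ is bounded in $L_2$, so $S_n-\tilde S_n$ is tight. The latter is a sum of i.i.d.\ terms whose largest modulus tends to $0$ a.s., by continuity of $X$. Its limit laws are therefore Gaussian, possibly degenerate \cite[\S26]{GK}. Passing to a joint limit along a subsequence, we see that $X(0,1)-\tilde X(0,1)$ is distributed like the sum of a Gaussian variable and a square integrable one. Thus $X(0,1)\in L_2$.
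\end{proof}

We call a flow \emph{bounded} if it satisfies \eqref{bounded}. It is convenient to allow $\eps=0$ here. We enlarge $C_0$ so that for $\eps=0$ the \emph{Brownian flows} $\sqrt v\,(B(b)-B(a))$, $0\le v\le2v_*$, are bounded.

\begin{lemma}\label{upperW}
$\|W(a,b)\|_4\le K(b-a)^H$, where $K$ depends only on $g$ and the law of $\xi_0$.
\end{lemma}

\begin{proof}
For $[a,b]\subset[j,j+1]$, equation \eqref{seed} and the bound $|f_2(s,x)|\le C|x|$ give
\begin{equation}\label{cell}
|W(a,b)-2^{H-1}\theta\xi_j(b-a)|\le C\eps\,\theta|\xi_j|(b-a) .
\end{equation}
An interval of length $n$ with integer endpoints can be bisected repeatedly at integer points, as evenly as possible, down to unit cells. At depth $k$ we bisect at most $2^k$ intervals, of length at most $2n2^{-k}$. All terms are centered, by symmetry. The cells contribute at most $C\sqrt n\|\xi_0\|_4$ to the norm, and the terms $\eps J$ at most $Cn^H$, as in \eqref{hoef}. A general interval consists of at most one such interval and at most two parts of cells; we use \eqref{defect} and \eqref{cell}.
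\end{proof}

\subsection{From one scale to the next}

In this subsection $X$ is a random $\tau$-solution, $\tau\le2$, whose restrictions to the cells $[j-1,j]$, $1\le j\le N$, are i.i.d.\ up to translation. We put $Y_j=X(j-1,j)$ and
\[
\si=\sqrt{\Var Y_1},\qquad M_p=\sup_{0\le a<b\le1}\frac{\|X(a,b)\|_p}{(b-a)^\ga}\quad(p=2,4).
\]
The same quantities for $X^{[N]}$ are denoted by $\si'$, $M_p'$. We assume that $M_4'<\infty$, and that $X$ is either symmetric or a scale invariant flow. In both cases
\begin{equation}\label{meanM}
|\Ex Y_1|\le C\eps M_2 .
\end{equation}
Indeed, in the second case $(2-2^H)|\Ex Y_1|=\eps|\Ex J(0,1,2)|\le C\eps\|Y_1\|_2$.

Let $\Gamma$ be the set of pairs $\al<\be$ in $[0,N]$ lying in different cells. Let $X^\lin(I)$ be the sum of the values of $X$ on the nonempty intersections of $I$ with the cells. Iterating \eqref{add} we get
\begin{equation}\label{lin}
X(a,b)=X^\lin(a,b)+\eps\iint_{\Gamma\cap[a,b]^2}f_\tau(\be-\al,X(\al,\be))\,d\al\,d\be .
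\end{equation}
The area of the part of $\Gamma$ where $\be-\al\in ds$ is at most $N\min(1,s)\,ds$.

\begin{lemma}\label{step}
(a) $M_p'\le C\si+(CN^{-1/10}+C_N\eps)M_p$ for $p=2,4$;

(b) $|\si'-\si|\le C_N\eps M_2$;

(c) $\si'^2\ge\si^2+\eps\bigl(h(0)\si^2\ln N-CM_4^2-C_N(\eps M_4^2+M_4^4)\bigr)$.
\end{lemma}

\begin{proof}
(a) Put $K_p=N^{H-\ga}M_p'$. It is the supremum of $\|X(a,b)\|_p/(b-a)^\ga$ over $[a,b]\subset[0,N]$. By \eqref{fb} and \eqref{lin},
\begin{equation}\label{linerr}
\|X(a,b)-X^\lin(a,b)\|_p\le C_N\eps K_p(b-a)^\ga .
\end{equation}
The sum $X^\lin(a,b)$ contains at most two incomplete cells, each of norm at most $M_p\min(1,b-a)^\ga$, and $k\le b-a$ complete cells. The sum over the complete cells has norm at most $C(\sqrt k\,\si+k^{1/4}M_p)+k|\Ex Y_1|$. Using \eqref{meanM} and $1/4<\ga<1/2$, we get
\[
K_p\le CN^{1/2-\ga}\si+(C+C_N\eps)M_p+C_N\eps K_p .
\]
This gives (a), and also $K_p\le C_NM_p$.

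(b) follows from \eqref{linerr} with $[a,b]=[0,N]$, since $N^{-H}\sqrt N=1+O_N(\eps)$.

(c) Write $X(0,N)=S+\eps T$, where $S=\sum Y_j$ and $T$ is the integral in \eqref{lin}. Then $\Var X(0,N)\ge N\si^2+2\eps\Cov(S,T)$. Put $s=\be-\al$. In $\Cov(S,T)$ we replace $f_\tau$ by $g'(0)(s+\tau)^{-2}X$. By \eqref{fb} and H\"older's inequality the error is at most
\[
C_NM_4^4\iint_\Gamma s^{3\ga-2H-2}\,d\al\,d\be\le C_NM_4^4 ,
\]
since $3\ga>2H$. Next we replace $X$ by $X^\lin$, with an error at most $C_N\eps M_4^2$. By independence of the cells,
\[
\Cov(S,X^\lin(\al,\be))\ge(s-2)^+\si^2-2M_4^2\min(1,s)^\ga .
\]
Further, $\iint_\Gamma s^{-2}\min(1,s)^\ga\le CN$, and
\[
\iint_\Gamma\frac{(s-2)^+}{(s+\tau)^2}\ge\int_2^N\frac{(N-s)(s-2)}{(s+2)^2}\,ds\ge N\ln N-CN .
\]
Since $g'(0)>0$, we obtain
\[
\Cov(S,T)\ge N\bigl(g'(0)\si^2\ln N-CM_4^2\bigr)-C_N(\eps M_4^2+M_4^4).
\]
It remains to use $\si'^2=N^{-1-\eps}\Var X(0,N)$, $N^{-\eps}=1-\eps\ln N+O_N(\eps^2)$, and $2g'(0)-1=h(0)$.
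\end{proof}

\subsection{Zero is repelling}\label{ss:repel}

\begin{lemma}\label{repel}
There exist $N$, $\Lambda\ge2$ and $\si_0>0$, depending only on $g$, such that for small $\eps$, in the setting of Lemma \ref{step}:

(a) $M_p'\le\Lambda\si/8+M_p/4$ for $p=2,4$;

(b) if $M_2\le\Lambda\si$, then $\si'\ge\si/2$ and $M_2'\le\Lambda\si'$;

(c) if $M_4\le\Lambda\si$ and $\si\le\si_0$, then $\si'\ge(1+\eps)\si$.
\end{lemma}

\begin{proof}
Let $C\ge1$ serve in all of Lemma \ref{step}. Take $\Lambda=8C$, and then $N$ so large that $CN^{-1/10}\le1/8$ and $h(0)\ln N\ge C\Lambda^2+4$. Finally take $\si_0$ and $\eps$ so small that $C_N\eps\le1/8$, $C_N\eps\Lambda\le1/2$ and $C_N(\eps\Lambda^2+\si_0^2\Lambda^4)\le1$.
\end{proof}

We keep this $N$ until the end of the section, and put
\[
v_0=(\si_0/4N)^2,\qquad c_0=1/(2\ln N).
\]

\begin{definition}
$\G_\eps$ is the set of (distributions of) bounded flows such that $\Var X(0,\ell)\ge v_0\ell^{2H}$ for all $\ell>0$.
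\end{definition}

\begin{lemma}\label{inG}
Every nonzero scale invariant flow belongs to $\G_\eps$.
\end{lemma}

\begin{proof}
It is bounded by Lemma \ref{upper}. Here $M_4'=M_4$ and $\si'=\si$, so \ref{repel}(a) gives $M_4\le\Lambda\si$. Thus $\si>0$, and \ref{repel}(c) excludes $\si\le\si_0$.
\end{proof}

\begin{lemma}\label{limits}
Under the assumptions of Theorem \ref{main}(c), the fields $X^\delta$ are tight for locally uniform convergence, and all their limit points as $\delta\to0$ belong to $\G_\eps$.
\end{lemma}

\begin{proof}
By \eqref{add}, \eqref{defect} and Lemma \ref{upperW},
\begin{equation}\label{incr}
\|X^\delta(a,b)-X^\delta(a',b')\|_4\le K'(|a-a'|+|b-b'|)^H
\end{equation}
uniformly in $\delta$. Since $4H>2$, Kolmogorov's criterion gives tightness. Let $X$ be the limit along a sequence $\delta_k\to0$. Equation \eqref{add} passes to the limit by dominated convergence. So does independence. Invariance under translations by $\delta_k\Z$ becomes stationarity. Thus $X$ is a flow, and it is bounded by Lemmas \ref{upperW} and \ref{upper}.

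Denote by $\si_{(n)}$, $M_{p,n}$ the quantities $\si$, $M_p$ for $W^{[N^n]}$. By \eqref{cell},
\[
\si_{(0)}\ge\tfrac12\theta\|\xi_0\|_2,\qquad M_{2,0}\le2\si_{(0)},\qquad M_{4,0}/\si_{(0)}\le2\|\xi_0\|_4/\|\xi_0\|_2 .
\]
By \ref{repel}(b) and induction, $M_{2,n}\le\Lambda\si_{(n)}$ and $\si_{(n+1)}\ge\si_{(n)}/2$ for all $n$. By \ref{repel}(a), the ratios $r_n=M_{4,n}/\si_{(n)}$ satisfy $r_{n+1}\le\Lambda/4+r_n/2$. Hence $r_n\le\Lambda$ for $n\ge n_1$, where $n_1$ does not depend on $\theta$. Now \ref{repel}(c) and induction give
\[
\si_{(n)}\ge\min\bigl(\si_0/2,\ 2^{-n_1}\si_{(0)}(1+\eps)^{n-n_1}\bigr)\qquad(n\ge n_1).
\]
If $\delta N^n$ stays bounded away from $0$ as $\delta\to0$, then $\theta(1+\eps)^n\to\infty$, by the choice of $c_0$.

Passing to a subsequence, we may assume that $\delta_kN^{n_k}\to\ell_0\in[1,N]$ for some integers $n_k$. Second moments converge, by \eqref{incr}. Hence $X(0,\ell)$ has standard deviation at least $\frac12\si_0\ell^H$ for every $\ell\in\ell_0N^\Z$. For $\ell\le\ell'\le N\ell$, independence and \eqref{defect} show that $X(0,\ell')$ has standard deviation at least $(\frac12\si_0-C\eps)\ell^H\ge\sqrt{v_0}\,\ell'^H$.
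\end{proof}

In particular, $\G_\eps$ is not empty. We are going to show that it is a single point.

\section{Gluing Triangles}\label{s:glue}

\subsection{Forward and backward}

On a rectangle $(0,p_0]\times(0,q_0]$ we write $s=p+q$ and introduce
\[
d\nu=s^{-2}\,dp\,dq,\qquad(\K\phi)(p,q)=\int_0^p\!\!\int_0^q\phi\,d\nu .
\]
Let $\B_\kappa$ be the Banach space of continuous functions with the norm $\sup s^{-\kappa}|\phi|$. The image of $\nu$ under $s$ is at most $ds/s$. Hence
\begin{equation}\label{K}
|\phi|\le s^\kappa\quad\text{implies}\quad|\K\phi|\le s^\kappa/\kappa\qquad(\kappa>0).
\end{equation}
Consequently, for small $\eps$ and any measurable function $\zeta$, the equation
\begin{equation}\label{goursat}
U=\K\bigl[s^Hg(s^{-H}(\zeta+\eps U))\bigr]
\end{equation}
has a unique solution $U\in\B_H$, of norm at most $C$. The right-hand side is a contraction, so $U$ is the limit of Picard iterations.

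\begin{lemma}\label{determ}
The restriction of a $0$-solution $X$ to $[a,b]$ is

(a) a Borel function of its restrictions to $[a,c]$ and $[c,b]$, for any $c\in(a,b)$;

(b) a Borel function of the two paths $X(a,\cdot)$ and $X(\cdot,b)$ on $[a,b]$.
\end{lemma}

\begin{proof}
(a) The function $U(p,q)=J(c-p,c,c+q)$ belongs to $\B_H$ and solves \eqref{goursat} with $\zeta(p,q)=X(c-p,c)+X(c,c+q)$. Further, $X(c-p,c+q)=\zeta+\eps U$.

(b) On the set $\{b'-a'\ge\eta\}$, \eqref{rect} is a Volterra equation for $X(a',b')$ whose nonlinearity is uniformly Lipschitz. Picard iterations converge there, for every $\eta>0$.
\end{proof}

\subsection{The state of an interval}

Let $\Ec$ be the separable Banach space of triples $z=(y,l,r)$, where $y\in\R$ and $l,r$ are functions on $(0,1)$, with the norm
\[
\|z\|^4=y^4+\int_0^1\bigl(l(x)^4+r(x)^4\bigr)\,x^{-1-4\ga}\,dx .
\]
We treat $y$ also as a linear functional on $\Ec$. The \emph{state} of an interval $I=[a,b]$ of length $\ell$ is
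\[
Z_I=\ell^{-H}\bigl(X(a,b),\ x\mapsto X(a,a+\ell x),\ x\mapsto X(b-\ell x,b)\bigr).
\]
By \ref{determ}(b) it determines the restriction of $X$ to $I$. For a bounded flow, \eqref{bounded} and Minkowski's inequality show that $\|Z_I\|$ has $L_p$ norm at most $C\sqrt p$ for $p\ge4$. Thus $Z_I\in\Ec$ a.s., and
\begin{equation}\label{expm}
\Ex e^{\|Z_I\|}\le C,\qquad\|\Ex Z_I\|\le C\eps .
\end{equation}

A map between Banach spaces will be called \emph{smooth} if it is of class $C^2$ and its second derivative is locally Lipschitz. By $\|D^3F(z)\|$ we mean the Lipschitz constant of $D^2F$ at the point $z$, that is, the upper limit of the difference quotients. It obeys the usual chain rule estimates.

Given $z_1,z_2\in\Ec$, let $U$ solve \eqref{goursat} on $(0,1]^2$ with $\zeta(p,q)=r_1(p)+l_2(q)$.

\begin{lemma}\label{smooth}
The map $(z_1,z_2)\mapsto U$ from $\Ec^2$ to $C([0,1]^2)$ is smooth. The map and its first three derivatives are bounded by $C$, uniformly in small $\eps\ge0$.
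\end{lemma}

\begin{proof}
Restrict $\nu$ to $\{s\ge\eta\}$, getting an operator $\K_\eta$ and a solution $U_\eta$. The right-hand side of \eqref{goursat} is now a $C^3$ function of $(z_1,z_2,U)\in\Ec^2\times\B_\ga$, since $g^{(4)}$ is bounded and $\zeta\in L_4$. It is a uniform contraction in $U$. So $U_\eta$ is a $C^3$ function of $(z_1,z_2)$. By \eqref{K}, $\|U_\eta-U\|_{\B_\ga}\le C\eta^{H-\ga}$, uniformly in $z_1,z_2$. It suffices to bound the first three derivatives of $U_\eta$ uniformly in $\eta$. Indeed, the first two derivatives then converge uniformly, by interpolation, and the Lipschitz bound on the second one is preserved.

Put $\ga_k=H-k(H-\ga)$; note that $\ga_3\ge0.18$. Say that $\phi$ is of \emph{type $k$} ($k=1,2,3$) if the norm of $s^{-\ga_k}\phi$ in $L_{4/k}(\nu)$ is at most $C$ on every shell $\{2^{-i}<s\le2^{1-i}\}$. Each shell has $\nu$-measure at most $\ln2$. Hence a function of norm at most $C$ in $\B_{\ga_k}$ is of type $k$. Summing a geometric series over the shells, we see that $\K_\eta$ maps functions of type $k$ into a bounded subset of $\B_{\ga_k}$. By H\"older's inequality, if $\phi_1,\dots,\phi_j$ are of types $k_1,\dots,k_j$ with sum $k\le3$, then
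\begin{equation}\label{prod}
s^{H-jH}\phi_1\cdots\phi_j\quad\text{is of type }k .
\end{equation}

All derivatives below are taken in directions of norm at most $1$. The derivative $D\zeta$ is of type $1$, because $\int_0^1(p+q)^{-2-4\ga}dq\le p^{-1-4\ga}$. Differentiating the equation $k$ times gives
\[
D^kU_\eta=\eps\,\K_\eta\bigl[g'(\cdot)\,D^kU_\eta\bigr]+\K_\eta[\Psi_k].
\]
Here $\Psi_1=g'(\cdot)D\zeta$. For $k=2,3$, $\Psi_k$ is a sum of terms
\[
s^{H-jH}g^{(j)}(\cdot)\prod_{i=1}^jD^{k_i}(\zeta+\eps U_\eta),\qquad j\ge2,\quad k_1+\dots+k_j=k .
\]
By \eqref{K} the operator $\phi\mapsto\eps\K_\eta[g'(\cdot)\phi]$ has norm at most $1/2$ on $\B_{\ga_k}$. By induction on $k$ and \eqref{prod}, $\Psi_k$ is of type $k$ and $\|D^kU_\eta\|_{\B_{\ga_k}}\le C$.
\end{proof}

We denote $\rho(z_1,z_2)=U(1,1)$. As $\eps\to0$, this function converges pointwise to its value for $\eps=0$, by dominated convergence. Its second derivatives in any fixed direction converge as well, since the third derivatives are uniformly bounded.

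\subsection{Gluing $N$ intervals}

The state of $[0,2]$ is a function of the states $z_1,z_2$ of $[0,1]$ and $[1,2]$. It is a linear function plus $2^{-H}\eps$ times the triple
\[
\bigl(U(1,1),\ U(1,2x-1)\mathbf 1_{x>1/2},\ U(2x-1,1)\mathbf 1_{x>1/2}\bigr).
\]
Iterating, we see that the state of an interval is $\Phi(z_1,\dots,z_N)$, where $z_j$ are the states of its $N$ equal parts, and
\begin{equation}\label{Phi}
\Phi(z_1,\dots,z_N)=\sum_{j=1}^NA_jz_j+\eps R(z_1,\dots,z_N).
\end{equation}
By Lemma \ref{smooth}, $R$ is smooth, and it is bounded by $C_N$ together with its first three derivatives.

The linear part is read off from $X^\lin$:
\[
A_jz=N^{-H}(y\,e_j+S_jz),\qquad e_j=\bigl(1,\ \mathbf 1_{x>j/N},\ \mathbf 1_{x>(N+1-j)/N}\bigr),
\]
\[
S_jz=\bigl(0,\ l(Nx-j+1),\ r(Nx-N+j)\bigr),
\]
where $l,r$ are extended by $0$ outside $(0,1)$. Put $k_j=\min(j,N+1-j)$. Then $\|e_j\|\le C(N/k_j)^\ga$. The inequality $j-1+x\ge jx$ for $0<x<1$ gives $\|S_j\|\le N^\ga k_j^{-\ga-1/4}$. Thus
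\[
N^{-H}\|e_j\|+\|A_j\|\le\om_j:=CN^{-1/10}k_j^{-2/5},\qquad
N^{-H}\|S_j\|\le\om_j':=N^{-1/10}k_j^{-13/20}.
\]
For large $N$ we have $\om_j'\le\om_j\le1/2$, and
\begin{equation}\label{sums}
\sum_j\om_j^2\le C,\qquad\sum_j(\om_j^3+\om_j\om_j')\le CN^{-1/5}.
\end{equation}

\section{Uniqueness}\label{s:uniq}

\subsection{The slow variable}

\begin{lemma}\label{brown}
Let $X_k$ be bounded flows with parameters $\eps_k\to0$ ($\eps_k\ge0$), and let $\Ex X_k(0,1)^2\to v$. Then $X_k$ converges in distribution to $\sqrt v\,(B(b)-B(a))$, locally uniformly. The states $Z_{[0,1]}$ converge in distribution in $\Ec$.
\end{lemma}

\begin{proof}
Tightness follows from \eqref{bounded} with $p=8$, \eqref{defect} and Kolmogorov's criterion. A limit point is additive and continuous, with stationary independent increments of mean $0$ and variance $v$ per unit length. For the states we note that the contribution of $x<\eta$ to $\Ex\|Z_{[0,1]}\|^4$ is at most $C\eta^{2-4\ga}$.
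\end{proof}

For a bounded flow put $w(\ell)=\ell^{-2H}\Ex X(0,\ell)^2$. Let $Z_1,Z_2$ be the states of two adjacent intervals of length $\ell$, and let $\varphi(z_1,z_2)=(y_1+y_2)\rho(z_1,z_2)$. The state of their union has first coordinate $2^{-H}(y_1+y_2+\eps\rho)$. Therefore
\begin{equation}\label{w}
w(2\ell)=2^{-\eps}\Bigl(w(\ell)+(\Ex y(Z_1))^2+\eps\,\Ex\varphi(Z_1,Z_2)+\tfrac12\eps^2\,\Ex\rho(Z_1,Z_2)^2\Bigr).
\end{equation}
For $\eps=0$ and $X(a,b)=\sqrt v\,(B(b)-B(a))$, Gaussian integration by parts gives
\[
\Ex X(0,2)\,g\bigl(s^{-1/2}X(1-p,1+q)\bigr)=v\,s^{1/2}\,\Ex g'(B(v)).
\]
Since $\int_0^1\!\int_0^1(p+q)^{-1}dp\,dq=2\ln2$, in this case $\Ex\varphi(Z_1,Z_2)$ equals
\[
\psi(v)=\ln2\cdot v\,(1+h(v)).
\]

\begin{lemma}\label{near}
$w(\ell)\to v_*$ as $\eps\to0$, uniformly in $X\in\G_\eps$ and $\ell>0$.
\end{lemma}

\begin{proof}
The class of bounded flows is invariant under scaling. So \eqref{w} and Lemma \ref{brown} give
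\[
w(2\ell)-w(\ell)=\eps\bigl(\ln2\cdot w(\ell)\,h(w(\ell))+o(1)\bigr),
\]
uniformly in $X$ and $\ell$. Also $v_0\le w\le C$. Choose $\ell$ with $w(2\ell)\ge\sup w-\eps^2$. Then $w(2\ell)-w(\ell)\ge-\eps^2$, so $h(w(\ell))\ge-o(1)$. By \eqref{hyp}, $w(\ell)\le v_*+o(1)$, and hence $\sup w\le v_*+o(1)$. The infimum is treated in the same way.
\end{proof}

\subsection{Comparing two flows}

For a smooth $F:\Ec\to\R$ put
\[
[F]=\sup_{z}\ e^{-\|z\|}\max_{k=1,2,3}\|D^kF(z)\| .
\]
Then $|F(z)-F(0)|\le[F]e^{\|z\|}$. Let $X,\tilde X$ be independent bounded flows with the same $\eps\ge0$. We define
\[
d_\ell(F)=\Ex F(Z_{[0,\ell]})-\Ex F(\tilde Z_{[0,\ell]}),
\]
\[
\bd=\sup_\ell\sup_{[F]\le1}|d_\ell(F)|,\qquad\bv=\sup_\ell|d_\ell(y^2)| .
\]
Both suprema are finite by \eqref{expm}. Note that $d_\ell(y^2)=w(\ell)-\tilde w(\ell)$.

\begin{lemma}\label{means}
$\|\Ex Z_{[0,\ell]}-\Ex\tilde Z_{[0,\ell]}\|\le C\eps\bd$ for all $\ell$.
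\end{lemma}

\begin{proof}
Let $m(\ell)=\Ex X(0,\ell)-\Ex\tilde X(0,\ell)$. Then
\[
m(2\ell)-2m(\ell)=\eps\ell^H\bigl(\Ex\rho(Z_1,Z_2)-\Ex\rho(\tilde Z_1,\tilde Z_2)\bigr).
\]
Replacing one argument at a time and using Lemma \ref{smooth}, we bound the bracket by $C\bd$. As in \eqref{mean}, $|m(\ell)|\le C\eps\bd\,\ell^H$ for all $\ell$. By stationarity, the vector in question is $\ell^{-H}(m(\ell),m(\ell x),m(\ell x))$.
\end{proof}

Fix $\ell$, and let $Z_i$, $\tilde Z_i$ be the states of $[(i-1)\ell,i\ell]$. For $1\le j\le N$ put
\begin{gather*}
F_j(z)=\Ex F\bigl(\Phi(Z_1,\dots,Z_{j-1},z,\tilde Z_{j+1},\dots,\tilde Z_N)\bigr),\\
V_j=\sum_{i<j}A_iZ_i+\sum_{i>j}A_i\tilde Z_i .
\end{gather*}

\begin{lemma}\label{aver}
$\Ex e^{\|V_j\|}\le C$. If $[F]\le1$, then
\begin{gather*}
\|D^kF_j(z)\|\le(C\om_j^k+C_N\eps)\,e^{\|z\|/2}\qquad(k=1,2,3),\\
\|DF_j(z)-\Ex DF(V_j+A_jz)A_j\|\le C_N\eps\,e^{\|z\|/2},\\
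\|D^2F_j(0)-\Ex D^2F(V_j)(A_j\,\cdot\,,A_j\,\cdot\,)\|\le C_N\eps .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{Phi} and \eqref{expm}, the sum $\sum_{i<j}A_iZ_i$ differs by $O_N(\eps)$ from the conditional expectation of $Z_{[0,N\ell]}$ given $Z_1,\dots,Z_{j-1}$. By Jensen's inequality its exponential moment is at most $C$. The same holds for the second sum in $V_j$, and the two sums are independent.

The argument of $F$ in the definition of $F_j$ is $V_j+A_jz+\eps R$. Its norm is at most $\|V_j\|+\|z\|/2+C_N\eps$. Its first derivative in $z$ is $A_j+O_N(\eps)$, and its second and third derivatives are $O_N(\eps)$. The three estimates follow by the chain rule and the mean value theorem.
\end{proof}

\begin{lemma}\label{lind}
Put $c_\ell(F)=\frac12N^{-2H}\sum_j\Ex D^2F(V_j)(e_j,e_j)$. Then $|c_\ell(F)|\le C[F]$, and
\begin{equation}\label{lindeq}
|d_{N\ell}(F)-c_\ell(F)\,d_\ell(y^2)|\le(CN^{-1/5}+C_N\eps)\,[F]\,\bd .
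\end{equation}
Consequently, $\bd\le C\bv$ for small $\eps$.
\end{lemma}

\begin{proof}
Let $[F]\le1$. The bound on $c_\ell$ follows from \eqref{sums}. Replacing the states one at a time, we get $d_{N\ell}(F)=\sum_jd_\ell(F_j)$. Expand
\[
F_j(z)=F_j(0)+DF_j(0)z+\tfrac12D^2F_j(0)(z,z)+P_j(z).
\]
The constant contributes nothing. The linear term contributes at most $C_N\eps\bd$, by Lemma \ref{means}. By Lemma \ref{aver} and $A_jz=N^{-H}(ye_j+S_jz)$, the quadratic term is
\[
\tfrac12N^{-2H}\,\Ex D^2F(V_j)(e_j,e_j)\,y^2
\]
plus a quadratic form of norm at most $C\om_j\om_j'+C_N\eps$. For $k=1,2,3$, Taylor's formula gives
\[
\|D^kP_j(z)\|\le(C\om_j^3+C_N\eps)\|z\|^{3-k}e^{\|z\|/2},
\]
so $[P_j]\le C\om_j^3+C_N\eps$. Summing over $j$ and using \eqref{sums}, we get \eqref{lindeq}. Finally, choose $N$ and then $\eps$ so that $CN^{-1/5}+C_N\eps\le1/2$. Taking suprema gives $\bd\le C\bv+\bd/2$.
\end{proof}

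\subsection{The slow variable contracts}

\begin{theorem}\label{unique}
For small $\eps>0$, the set $\G_\eps$ has exactly one element.
\end{theorem}

\begin{proof}
It is nonempty by Lemma \ref{limits}. For a pair of bounded flows put
\[
G_\ell(z)=\Ex\varphi(z,\tilde Z_{[0,\ell]})+\Ex\varphi(Z_{[0,\ell]},z).
\]
Then $[G_\ell]\le C$ and $\Ex\varphi(Z_1,Z_2)-\Ex\varphi(\tilde Z_1,\tilde Z_2)=d_\ell(G_\ell)$. We subtract \eqref{w} for $\tilde X$ from \eqref{w} for $X$. The squared means differ by $O(\eps^2\bd)$, by \eqref{expm} and Lemma \ref{means}. The last terms also differ by $O(\eps^2\bd)$. Since $\bd\le C\bv$,
\begin{equation}\label{dw}
d_{2\ell}(y^2)=(1-\eps\ln2)\,d_\ell(y^2)+\eps\,d_\ell(G_\ell)+O(\eps^2\bv).
\end{equation}
In particular, $d_{\ell/N}(y^2)=d_\ell(y^2)+O_N(\eps\bv)$. So \eqref{lindeq} gives
\begin{equation}\label{dG}
|d_\ell(G_\ell)-c_{\ell/N}(G_\ell)\,d_\ell(y^2)|\le(CN^{-1/5}+C_N\eps)\,\bv .
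\end{equation}

Fix $N$. The coefficient $c_{\ell/N}(G_\ell)$ is a finite sum of expectations of second directional derivatives of $\varphi$. They are evaluated at linear combinations of independent states of intervals of lengths $\ell$ and $\ell/N$. These derivatives grow at most linearly and are equicontinuous on bounded sets, and they converge pointwise as $\eps\to0$. By Lemma \ref{brown} and \eqref{expm}, there is a number $\kappa_N$ with the following property:
\[
c_{\ell/N}(G_\ell)\to\kappa_N
\]
along every sequence of pairs of bounded flows and lengths $\ell$ such that $\eps\to0$ (the value $\eps=0$ is allowed), and $w,\tilde w$ tend to $v_*$ at both lengths.

To estimate $\kappa_N$, take $\eps=0$ and two Brownian flows with variances $v\ne\tilde v$. Here $d_\ell(y^2)=v-\tilde v$, $\bv=|v-\tilde v|$ and $d_\ell(G_\ell)=\psi(v)-\psi(\tilde v)$. Divide \eqref{dG} by $|v-\tilde v|$ and let $v,\tilde v\to v_*$. We obtain
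\[
|\kappa_N-\psi'(v_*)|\le CN^{-1/5},\qquad\psi'(v_*)=\ln2\cdot\bigl(1+v_*h'(v_*)\bigr).
\]

Now let $X,\tilde X\in\G_\eps$. By Lemma \ref{near}, $c_{\ell/N}(G_\ell)=\kappa_N+o(1)$ as $\eps\to0$, uniformly in $X,\tilde X,\ell$. Put $\chi=-\ln2\cdot v_*h'(v_*)>0$. From \eqref{dw} and \eqref{dG},
\[
|d_{2\ell}(y^2)|\le(1-\chi\eps)\,|d_\ell(y^2)|+\eps\bigl(CN^{-1/5}+o(1)\bigr)\bv .
\]
Choose $N$ with $CN^{-1/5}\le\chi/4$, and then $\eps$ so small that the term $o(1)$ is at most $\chi/4$. The supremum over $\ell$ gives $\bv\le(1-\chi\eps/2)\bv$. Hence $\bv=0$ and $\bd=0$.

Sines and cosines of continuous linear functionals have finite $[\,\cdot\,]$. So $Z_{[0,\ell]}$ and $\tilde Z_{[0,\ell]}$ have the same distribution for every $\ell$. By \ref{determ}(b) and stationarity, so do $X$ and $\tilde X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a,c)]
The set $\G_\eps$ is invariant under $X\mapsto X^{[\lambda]}$ and $X\mapsto-X$. Its only element is therefore scale invariant and symmetric. Item (a) follows from Lemmas \ref{null}, \ref{inG} and \ref{near}. Item (c) follows from Lemma \ref{limits} and \eqref{resc}.
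\end{proof}

\section{The Noise Is Black}\label{s:black}

\subsection{The noise}

From now on $X$ is the element of $\G_\eps$, and $Y=X(0,1)$. Thus $\Ex Y=0$ and $\Ex Y^2=v_\eps$. The $\si$-field $\F_I=\F_{a,b}$ is generated by the restriction of $X$ to $I=[a,b]$, and also by $Z_I$. The $\si$-fields $\F_{a,c}$ and $\F_{c,b}$ are independent, and they generate $\F_{a,b}$ by \ref{determ}(a). Continuity of the $\si$-fields and of the shifts follows from continuity of $X$. So we have a nontrivial noise.

Let $Q$ be the orthogonal projection onto its first chaos. We use the following theorem of \cite[Sect.~6.1]{Ts}. If $F\in L_2(\F_{0,1})$, and $I$ runs over the partition of $[0,1]$ into $N^n$ equal parts, then
\begin{equation}\label{Q}
QF=\lim_{n\to\infty}\sum_I\bigl(\Ex(F\mid\F_I)-\Ex F\bigr)\quad\text{in }L_2 .
\end{equation}
In particular, for each fixed partition, $QF$ is the orthogonal sum of the vectors $Q\,\Ex(F\mid\F_I)\in L_2(\F_I)$.

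All states $Z_I$ have the same distribution $\mu$, so every $L_2(\F_I)$ is identified with $L_2(\mu)$. Shifts and scalings preserve the first chaos. Hence $Q$ becomes one and the same operator on $L_2(\mu)$ for all $I$. We write $|F|_0$ for the standard deviation of $F$ under $\mu$; by \eqref{expm}, $|F|_0\le C[F]$.

\subsection{A first chaos would force near additivity}

\begin{lemma}\label{ifnot}
If the noise is not black, then $\|Y-QY\|_2\le C\eps$.
\end{lemma}

\begin{proof}
If $Q\ne0$, then $Q\ne0$ on some $L_2(\F_I)$, and hence on $L_2(\mu)$. Functions with finite $[\,\cdot\,]$ are dense in $L_2(\mu)$. We choose such an $F$ with $t:=|QF|_0>0$.

Define $F_I$ by $\Ex(F(Z_{[0,1]})\mid\F_I)=F_I(Z_I)$. If $I_j$ is the $j$-th of the $N$ equal parts of $I$, then $F_{I_j}=(F_I)_j$, in the notation of Lemma \ref{aver} with $\tilde X$ a copy of $X$. Let $\sum_n$ denote the sum over the intervals of generation $n$. By \eqref{Q},
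\begin{equation}\label{tn}
t_n^2:=\sum\nolimits_n|F_I|_0^2\to t^2,\qquad\sum\nolimits_n|F_I-QF_I|_0^2=t_n^2-t^2\to0 .
\end{equation}

We claim that the functions $F_I$ are close to multiples of $y$. Let $[G]<\infty$ and put $a=N^{-H}\Ex DG(V_j)e_j$. Lemma \ref{aver} gives
\[
[G_j-ay]\le\bigl(C\om_j^2+C\om_j'+C_N\eps\bigr)[G].
\]
Indeed, in the first derivative, replacing $V_j+A_jz$ by $V_j$ costs at most $C\om_j^2\|z\|e^{\|z\|/2}[G]$, and dropping $S_j$ costs at most $C\om_j'[G]$. The second and third derivatives are estimated directly. For the function $y$ itself we have a better estimate: by \eqref{Phi}, $(y)_j-N^{-H}y$ has seminorm at most $C_N\eps$.

Starting with $a_{[0,1]}=0$ and $G_{[0,1]}=F$, we obtain recursively decompositions $F_I=a_Iy+G_I$ such that
\[
[G_{I_j}]\le\bigl(C\om_j^2+C\om_j'+C_N\eps\bigr)[G_I]+C_N\eps|a_I| .
\]
Put $\mathbf a_n^2=\sum_na_I^2$ and $\mathbf g_n^2=\sum_n[G_I]^2$. By \eqref{sums} and the triangle inequality in $l_2$,
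\[
\mathbf g_{n+1}\le(CN^{-1/10}+C_N\eps)\,\mathbf g_n+C_N\eps\,\mathbf a_n,\qquad
|\sqrt{v_\eps}\,\mathbf a_n-t_n|\le C\mathbf g_n .
\]
We fix a large $N$ depending only on $g$, and take $\eps$ small. Since $v_\eps\to v_*$, we get $\mathbf g_{n+1}\le\frac12\mathbf g_n+C\eps t_n$. Therefore
\[
\limsup\mathbf g_n\le C\eps t,\qquad\liminf\mathbf a_n\ge t/C .
\]
Finally, applying $1-Q$ to $a_Iy=F_I-G_I$ gives
\[
\mathbf a_n\,\|Y-QY\|_2\le\Bigl(\sum\nolimits_n|F_I-QF_I|_0^2\Bigr)^{1/2}+C\mathbf g_n .
\]
We let $n\to\infty$, use \eqref{tn}, and divide by $t$.
\end{proof}

\subsection{Every scale contributes a cubic term}

\begin{lemma}\label{cubic}
$\|Y-QY\|_2/\eps\to\infty$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Fix a multiple $n\ge16$ of $8$. Divide $[0,1]$ into $n$ equal cells $I_1,\dots,I_n$, and put $Y_i=n^HX(I_i)$. As in \eqref{lin},
\[
Y=n^{-H}\sum_iY_i+\eps T,\qquad T=\iint_\Gamma f_0(\be-\al,X(\al,\be))\,d\al\,d\be ,
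\]
where $\Gamma$ is the set of pairs $\al<\be$ lying in different cells. The products $Y_iY_jY_k$, $i<j<k$, are pairwise orthogonal, of norm $v_\eps^{3/2}$. They are orthogonal to every $L_2(\F_{I_m})$, hence to $QY$ and to each $Y_m$. By Bessel's inequality,
\[
\eps^{-2}\|Y-QY\|_2^2\ge v_\eps^{-3}\sum_{i<j<k}(\Ex TY_iY_jY_k)^2 .
\]

By Lemmas \ref{brown} and \ref{near}, dominated convergence in the integral, and \eqref{bounded}, each expectation converges as $\eps\to0$ to its value for the Brownian flow of variance $v_*$. Three Gaussian integrations by parts show that this value is
\[
v_*^3\,h'(v_*)\iint_\Gamma(\be-\al)^{-3}\prod_{m\in\{i,j,k\}}\bigl(\sqrt n\,|I_m\cap[\al,\be]|\bigr)\,d\al\,d\be .
\]
The integrand is nonnegative. Let $d=k-i\in[2,n/8]$ and $n/4<i\le n/2$. We keep only
\[
\al\in\Bigl[\frac{i-1-d}n,\frac{i-1}n\Bigr],\qquad\be\in\Bigl[\frac kn,\frac{k+d}n\Bigr].
\]
There the product equals $n^{-3/2}$, and $\be-\al\le4d/n$. So the integral is at least $1/(64\,d\sqrt n)$. For each $d$ there are $(d-1)n/4$ such triples. Consequently
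\[
\liminf_{\eps\to0}\ \eps^{-2}\|Y-QY\|_2^2\ge\frac{v_*^3\,h'(v_*)^2}{4\cdot64^2}\sum_{d=2}^{n/8}\frac{d-1}{d^2}.
\]
The right-hand side is unbounded in $n$, since $h'(v_*)\ne0$.
\end{proof}

The constant in Lemma \ref{ifnot} does not depend on $\eps$. So for small $\eps$, Lemma \ref{cubic} contradicts the conclusion of Lemma \ref{ifnot}, and the noise is black. This proves item (b) and completes the proof of Theorem \ref{main}.

\section{Miscellany}\label{s:misc}

\subsection{Back to random signs}

Here we use the language of \cite[Sects.~2, 3]{Ts}. Let $\xi_k$ be independent equiprobable signs, $\theta=1$ and $\delta=1/i$, where $i=1,2,\dots$ We regard $\xi_k$ as the sign placed at the point $k/i$.

\begin{corollary}\label{dyadic}
The black noise of Theorem \ref{main} is the refinement of a dyadic coarse factorization that is invariant under all coarse time shifts.
\end{corollary}

\begin{proof}
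For a coarse time interval $(s,t)$ put $X_{s,t}[i]=X^{1/i}(s[i],t[i])$. This variable depends only on the signs in $[s[i],t[i])$. Take countably many coarse intervals with dense refinements. The joint distributions of the corresponding variables converge. By \cite[Sect.~2.3]{Ts} they generate a coarse $\si$-field $\A$, whose refinement is the probability space of $X$. By \eqref{incr}, every $X_{s,t}$ is a coarse random variable, with refinement $X(s[\infty],t[\infty])$. Coarse shifts permute these variables, so they preserve $\A$. The $\A_{s,t}$ together generate $\A$.

The refinement of $\A_{s,t}$ contains $\F_{s[\infty],t[\infty]}$, and is independent of $\F_{-\infty,s[\infty]}\vee\F_{t[\infty],\infty}$. These two $\si$-fields generate everything. Hence the refinement equals $\F_{s[\infty],t[\infty]}$. By \cite[Sect.~3.1]{Ts}, a coarse $\si$-field on a product space is a product as soon as the refinements of its two factors generate its refinement. Thus $\A_{r,t}=\A_{r,s}\otimes\A_{s,t}$.
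\end{proof}

\begin{corollary}
Fix $p\in(0,1)$, and resample each sign with probability $p$, independently. Let $\hat u^{1/i}$ be the solution for the new data. Then $(u^{1/i},\hat u^{1/i})$ converges in distribution to a pair of independent copies of $u^*$.
\end{corollary}

\begin{proof}
Let $F$ be a bounded continuous function of finitely many $X_{s,t}$, and let $\mu_F[i]$ be its Fourier--Walsh spectral measure. The conditional expectation of $F[i]$ given the resampled signs has variance
\[
\int_{M\ne\emptyset}(1-p)^{2|M|}\,d\mu_F[i].
\]
By Corollary \ref{dyadic} and \cite[Sect.~3.3]{Ts}, the measures $\mu_F[i]$ converge weakly on the space of compact sets to a spectral measure of the noise. The latter is concentrated on perfect sets, since the noise is black \cite[Sect.~6.4]{Ts}. The integrand, extended by $0$ to the isolated point $\emptyset$, is upper semicontinuous and vanishes on perfect sets. So the variance tends to $0$. This gives asymptotic independence of finite-dimensional distributions, and tightness follows from Lemma \ref{limits}.
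\end{proof}

\subsection{What remains open}

Our proof is perturbative, and the equation depends explicitly on time.

\begin{question}
For $g=\sin$, how large can $\eps$ be in Theorem \ref{main}?
\end{question}

\begin{question}
What is the Hausdorff dimension of the spectral sets of this noise? Lemma \ref{cubic} suggests that it is of order $\eps^2$. Are the noises for different $\eps$ pairwise nonisomorphic?
\end{question}

\begin{question}
Can a scalar wave equation with constant coefficients and an autonomous nonlinearity produce a black noise in the same way?
\end{question}

\end{document}
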